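\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Nonlinear Systems with Oscillating Dirichlet Conditions]{Homogenization of Nonlinear Systems with Oscillating Dirichlet Conditions in Space-Time Domains}
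\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that strongly monotone nonlinear parabolic systems, with periodically oscillating coefficients and Dirichlet data, homogenize at an algebraic rate in dimension $d\ge3$. The domain may move in time. It can be any smooth domain with uniformly convex time slices, or almost any rotation of an arbitrary smooth domain. The elliptic case follows, and in these dimensions it extends the theorem of G\'erard-Varet and Masmoudi from linear to nonlinear systems. The proof uses no maximum principle, Poisson kernel or pointwise regularity.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about boundary layers in the periodic homogenization of nonlinear systems. Let $d\ge3$, $N\ge1$ and $T>0$. Given bounded smooth domains $\Omega(t)\subset\R^d$ that vary smoothly with $t$, put
\[
\Omega_T:=\bigcup_{0<t<T}\Omega(t)\times\{t\},\qquad \partial_l\Omega_T:=\bigcup_{0<t<T}\partial\Omega(t)\times\{t\},
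\]
and $\partial_p\Omega_T:=\partial_l\Omega_T\cup(\Omega(0)\times\{0\})$. The unknown $u^\eps:\Omega_T\to\R^N$ solves
\begin{equation}\label{main}
\left\{\begin{aligned}
&\partial_tu^\eps-\nabla\cdot a\big(\nabla u^\eps,\tfrac x\eps,\tfrac t{\eps^2}\big)=0&&\text{in }\Omega_T,\\
&u^\eps=g\big(x,\tfrac x\eps,t,\tfrac t{\eps^2}\big)&&\text{on }\partial_p\Omega_T.
\end{aligned}\right.
\end{equation}
The flux $a(P,y,\tau)$ is Lipschitz and strongly monotone in $P$, and both $a$ and $g$ are periodic in the fast variables $(y,\tau)$. The hypotheses, listed in Section \ref{s.ass}, cover linear systems. They also cover elastic materials that respond differently to tension and compression, such as
\[
a(P,y)=\alpha(y)(P+P^T)+\big(\beta_+(y)(\tr P)_+-\beta_-(y)(\tr P)_-\big)I
\]
with Lipschitz periodic $\alpha>0$ and $\beta_\pm\ge0$. We ask whether $u^\eps$ converges as $\eps\to0$, and which boundary condition the limit satisfies.

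\smallskip

Oscillating Dirichlet data have been studied along two lines. The first concerns linear elliptic systems, where the question goes back to \cite{BLP}. G\'erard-Varet and Masmoudi \cite{GM} proved homogenization with an algebraic rate in uniformly convex domains. Nearly optimal rates were obtained by Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} and by Shen and Zhuge \cite{SZ}, and Zhuge \cite{Zhuge} treated domains of finite type. These works rest on the Poisson kernel estimates of Avellaneda and Lin \cite{AL}.

The second line concerns nonlinear scalar equations and rests on the comparison principle. For equations in non-divergence form, Barles and Mironescu \cite{BM} treated half-spaces and Feldman \cite{F} treated curved domains. Feldman and Kim \cite{FK} showed that the homogenized data can be discontinuous at every rational normal. Zhang \cite{Z} studied the non-divergence analogue of \eqref{main} in moving domains, and remarked that his method does not apply in divergence form. Feldman and Zhang \cite{FZ} analyzed the half-space problem for nonlinear scalar equations in divergence form and found discontinuities there too. They pointed out that the problem in bounded domains had not been studied for such equations.

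Neither approach applies to nonlinear systems. The difference of two solutions solves a linear system with merely measurable coefficients, which has no maximum principle and no pointwise estimates \cite{DG}. In high dimensions the solutions themselves may be unbounded \cite{SY}. Since the energy of $u^\eps$ is of order $1/\eps$, even a uniform $L^2$ bound is not evident.

\smallskip

We show that $u^\eps$ nevertheless converges to the solution of
\begin{equation}\label{hom}
\left\{\begin{aligned}
&\partial_t\bar u-\nabla\cdot\bar a(\nabla\bar u)=0&&\text{in }\Omega_T,\\
&\bar u=\bar g&&\text{on }\partial_p\Omega_T,
\end{aligned}\right.
\end{equation}
where $\bar a$ is the usual homogenized flux. On the bottom boundary $\bar g(x,0)=\int_{[0,1)^d}g(x,y,0,0)\,dy$. On the lateral boundary $\bar g$ comes from a \emph{boundary layer problem}. Let $a_\infty(P,\cdot)=\lim_{R\to\infty}R^{-1}a(RP,\cdot)$, and write $g^p(y,\tau)=g(x,y,t,\tau)$ for $p=(x,t)$. A blow-up at $p$ leads to
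\begin{equation*}
\text{(R)}\qquad\left\{\begin{aligned}
&\partial_\tau V-\nabla\cdot a_\infty(\nabla V,y,\tau)=0&&\text{in }\{y\cdot n>0\}\times\R,\\
&V=g^p&&\text{on }\{y\cdot n=0\}\times\R,
\end{aligned}\right.
\end{equation*}
where $n$ is the inner normal $\nu(p)$. We will solve (R) only for rational $n$. The problem is then periodic, and $V$ tends exponentially to a constant $\mu(p,n)$, its \emph{boundary layer limit}. The value $\bar g(p)$ is the limit of $\mu(p,n)$ along good rational approximations $n$ of $\nu(p)$.

\smallskip

Here is the mechanism of the proof. We cover the boundary by boxes of variable size $L$. In each box we replace the boundary by a rational hyperplane whose period is slightly smaller than the box. Curvature produces a phase error of order $L^2/\eps$ in a layer that carries energy $1/\eps$ per unit area. Gluing the solutions of (R) therefore leaves a residual of energy about
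\begin{equation}\label{heur}
\int_{\partial_l\Omega_T}\frac{L^4}{\eps^3}.
\end{equation}
The geometry of numbers lets us choose $L\le\sqrt\eps$ so that \eqref{heur} grows more slowly than any power of $1/\eps$. When $d=3$ it does not tend to zero. However, the energy estimate for monotone systems tolerates a weight $\operatorname{dist}(x,\partial\Omega(t))^s$ with a small $s>0$, and this gains a factor $\eps^{s/2}$. The same sum controls the differences between neighbouring boundary layer limits. It therefore shows that $\bar g$, though possibly discontinuous, is regular enough for \eqref{hom} to be well posed.

Several ingredients have precedents. Gluing half-space solutions is the strategy of \cite{GM}, and boxes adapted to the arithmetic of the normal appear in \cite{AKMP}. Rational approximation of the normal is used in \cite{FK,FZ}. Exponential decay in periodic half-spaces is the classical Saint-Venant estimate; see \cite{GW} for a nonlinear version. Energy estimates with small power weights go back to Ne\v cas \cite{Necas}.

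\smallskip

Our main results are the following. Condition (N), stated in Section \ref{s.ass}, is an averaged Diophantine condition on the normals.

\begin{mainthm}[Theorem \ref{final}]\label{thmA}
Let $d\ge3$ and assume (A1)--(A3) and (O). Suppose that every $\Omega(t)$ is uniformly convex, or more generally that (N) holds. Then there is a function $\bar g\in L^2(\partial_l\Omega_T)$, whose value at $p$ depends only on $a_\infty$, $g^p$ and $\nu(p)$, with the following properties. Problem \eqref{hom} has a unique solution $\bar u$ in the weighted energy class of Corollary \ref{wp}, and for all small $\eps$
\[
\|u^\eps-\bar u\|_{L^2(\Omega_T)}\le C\eps^\gamma .
\]
The exponent $\gamma>0$ depends only on $d$, $N$, the ellipticity constants and $\Omega_T$. For every $\Omega_T$ satisfying (O), condition (N) holds for almost every spatial rotation of $\Omega_T$.
\end{mainthm}

\begin{mainthm}\label{thmB}
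Under the same hypotheses, let $a$, $g$ and $\Omega(t)=\Omega$ be independent of $t$ and $\tau$. Let $u^\eps$ solve
\[
-\nabla\cdot a(\nabla u^\eps,x/\eps)=0\ \text{ in }\Omega,\qquad u^\eps=g(x,x/\eps)\ \text{ on }\partial\Omega .
\]
Then $\|u^\eps-\bar u\|_{L^2(\Omega)}\le C\eps^\gamma$ for all small $\eps$. Here $\bar u$ is the unique solution, in the weighted energy class, of $-\nabla\cdot\bar a(\nabla\bar u)=0$ in $\Omega$ with $\bar u=\bar g$ on $\partial\Omega$.
\end{mainthm}

We know of no earlier version of Theorem \ref{thmA} for systems, even linear ones. Some condition on the normals is needed, since a stationary flat face with rational normal can prevent convergence already for the heat equation. Three questions remain open. In dimension two, \eqref{heur} is of order at least $\eps^{-1/2}$ and the proof fails. Condition (N) excludes moving flat faces with rational normal, which \cite{Z} allows for scalar non-divergence equations. Finally, we make no attempt to find the best $\gamma$.

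\subsection{Outline}
Section \ref{s2} contains the assumptions and the weighted energy estimates. In Section \ref{s3} we solve (R) and choose the scale $L$. In Section \ref{s4} we transplant the solutions of (R) to the curved boundary and compare them with one another. Section \ref{s5} constructs $\bar g$ and solves \eqref{hom}. Section \ref{s6} treats the interior, and Section \ref{s7} completes the proofs of both theorems.

\section{Notations, Assumptions and Preliminaries}\label{s2}

For $p=(x,t)$ let $|p|_*=|x|+|t|^{1/2}$ and $S_r(p)=\{q:|q-p|_*<r\}$. A unit vector is \emph{rational} if it lies in $\R\Z^d$. For a unit vector $\nu$, the number $|\xi\wedge\nu|$ is the length of the projection of $\xi$ on $\nu^\perp$. Double integrals are over $\Omega_T$ unless stated otherwise, and $\partial_l\Omega_T$ carries the measure $d\mathcal H^{d-1}dt$. We write
\[
g_\eps(x,t)=g\big(x,\tfrac x\eps,t,\tfrac t{\eps^2}\big),\qquad \cL_\eps u=\partial_tu-\nabla\cdot a\big(\nabla u,\tfrac x\eps,\tfrac t{\eps^2}\big).
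\]
Throughout, $\eps$ is small, and the constants $C,c>0$ do not depend on $\eps$ or on the boundary point considered. Set $K=K_\eps=\log^2(1/\eps)$, so that $e^{-cK}$ is smaller than any power of $\eps$. The notation $X\lesssim Y$ means $X\le CK^CY$.

\subsection{The assumptions}\label{s.ass}
For $P\in\R^{N\times d}$ let $\cQ(P)=|P|^2$. When $N=d$ we also allow the choice $\cQ(P)=\frac12|P+P^T|^2$. In both cases $\int\cQ(\nabla\varphi)\ge\int|\nabla\varphi|^2$ if $\varphi$ is periodic or has zero boundary values.
\begin{itemize}
\item[(A1)] The flux $a$ is measurable, $a(0,\cdot)=0$, and for some $\lambda,\Lambda>0$
\[
(a(P,\cdot)-a(P',\cdot)):(P-P')\ge\lambda\cQ(P-P'),\qquad|a(P,\cdot)-a(P',\cdot)|\le\Lambda|P-P'|.
\]
\item[(A2)] Both $a$ and $g$ are $\Z^d\times\Z$-periodic in $(y,\tau)$. The function $g:\R^{2d+2}\to\R^N$ is $C^2$, with bounded derivatives of order at most two.
\item[(A3)] There is $a_\infty(P,y,\tau)$, positively homogeneous of degree one in $P$, with
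\[
|a-a_\infty|\le\Lambda,\qquad|a_\infty(P,y,\tau)-a_\infty(P,y',\tau)|\le\Lambda|P||y-y'|.
\]
\item[(O)] For $-1\le t\le T+1$, $\Omega(t)$ is the image of a fixed bounded smooth domain under a diffeomorphism of $\R^d$ that is smooth in $(x,t)$.
\end{itemize}
Note that $a_\infty$ inherits (A1) and periodicity from $a$. We fix a smooth function $\delta(x,t)$ with bounded derivatives which is positive exactly in $\Omega(t)$ and equals the signed distance to $\partial\Omega(t)$ near $\partial\Omega(t)$. There we put $\nu=\nabla\delta$. For $\sigma\in(0,1)$ define
\[
\cD_\sigma(\nu)=\inf_{\xi\in\Z^d\setminus\{0\}}|\xi\wedge\nu|\,|\xi|^{\frac12+\sigma}\in[0,1].
\]
\begin{itemize}
\item[(N)] For every $\sigma\in(0,1)$ we have $\int_{\partial_l\Omega_T}\cD_\sigma(\nu)^{-2+2\sigma}<\infty$.
\end{itemize}

\begin{lemma}\label{lemN}
Let $d\ge3$ and assume (O). Then (N) holds if the Gauss curvature of $\partial\Omega(t)$ vanishes nowhere for $0\le t\le T$. In general, it holds for almost every spatial rotation of $\Omega_T$.
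\end{lemma}

\begin{proof}
Since $\frac32(d-1)\ge d$, the measure of $\{\cD_\sigma<r\}$ in $S^{d-1}$ is at most
\[
C\sum_{\xi\ne0}\big(r|\xi|^{-\frac32-\sigma}\big)^{d-1}\le C_\sigma r^{d-1}.
\]
Hence $\cD_\sigma^{-2+2\sigma}\in L^1(S^{d-1})$. The first claim follows by changing variables through the Gauss map. For the second, average over $SO(d)$ and apply Fubini's theorem for $\sigma=\frac12,\frac13,\dots$. This suffices because the integrand in (N) decreases with $\sigma$.
\end{proof}

\subsection{Previous results}
We use the following standard facts.

\emph{Hardy's inequality and traces} \cite{Kufner}. Let $0\le s\le\frac12$. If $\varphi(0)=0$, then
\begin{equation}\label{hardy1}
\int_0^\ell z^{s-2}|\varphi|^2\,dz\le16\int_0^\ell z^s|\varphi'|^2\,dz .
\end{equation}
A function $w$ on $\Omega(t)$ with $\int\delta^s(|w|^2+|\nabla w|^2)<\infty$ has a trace in $L^2(\partial\Omega(t))$. The trace is almost everywhere the limit of $w$ along the normal, and
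\begin{equation}\label{collar}
\int_{\Omega(t)\cap\{\delta<r\}}|w|^2\le Cr\int_{\Omega(t)}\delta^s(|w|^2+|\nabla w|^2).
\end{equation}
The trace vanishes if and only if $\delta^{s/2}w\in H^1_0$. In that case, with $C$ independent of $s$,
\begin{equation}\label{hardy2}
\int_{\Omega(t)}\delta^{s-2}|w|^2\le C\int_{\Omega(t)}\delta^s|\nabla w|^2 .
\end{equation}

\emph{Monotone evolution equations} \cite[Chapter 2]{Lions}. Let $\mathcal A(t):H^1_0\to H^{-1}$ be measurable in $t$ and uniformly Lipschitz, with $\mathcal A(\cdot)0\in L^2H^{-1}$. Suppose that $\mathcal A(t)+C$ is uniformly strongly monotone. Then $w'+\mathcal A(t)w=0$ has a unique solution in $L^2H^1_0\cap CL^2$ for each initial value in $L^2$, and the usual energy estimate holds. This applies in $\Omega_T$ after a change of variables that fixes the domain, and it applies to periodic boundary conditions. If $\mathcal A$ is itself strongly monotone and periodic in $t$, the period map is a contraction, so there is a unique time-periodic solution.

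\emph{The parabolic Poincar\'e inequality.} Let $B$ be a ball of radius $r$, or the product of an interval of length $r$ and a flat torus with Poincar\'e constant at most $r$. If $\partial_tu=\nabla\cdot\Theta$ and $|\Theta|\le C|\nabla u|$ in $B\times I$, where $|I|\le Cr^2$, then for some constant vector $c_u$
\begin{equation}\label{poinc}
\int_{B\times I}|u-c_u|^2\le Cr^2\int_{B\times I}|\nabla u|^2 .
\end{equation}
(Use the spatial inequality around a smooth weighted mean of $u$. The equation controls the time derivative of that mean.)

\emph{The transference theorem} \cite{Ban}. Let $\Gamma\subset\R^d$ be a lattice of full rank. If all nonzero vectors of the dual lattice have length at least $\ell$, then every point of $\R^d$ is within $C_d/\ell$ of $\Gamma$.

\emph{The interior cell problem.} Let $\chi_P(y,\tau)$ be the periodic solution, with zero spatial mean, of $\partial_\tau\chi_P=\nabla\cdot a(P+\nabla\chi_P,y,\tau)$. Let $\bar a(P)$ be the mean of $a(P+\nabla\chi_P,\cdot)$ over the period cell. Then $\chi_0=0$. Testing the difference of two such equations with $\chi_P-\chi_{P'}$ gives
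\begin{equation}\label{chi}
\|\nabla\chi_P-\nabla\chi_{P'}\|_{L^2([0,1)^{d+1})}\le C|P-P'|,
\end{equation}
and shows that $\bar a$ satisfies (A1) with a larger $\Lambda$. We enlarge $\Lambda$ so that (A1) holds for both $a$ and $\bar a$.

\subsection{Energy lemmas}
In this subsection $b(P,x,t)$ is any flux satisfying (A1), and $\cL u=\partial_tu-\nabla\cdot b(\nabla u,x,t)$.

\begin{lemma}\label{cacc}
Suppose $\cL u_1-\cL u_2=\nabla\cdot F+f$ for $t_0<t<t_1$, and let $w=u_1-u_2$. If $\omega\ge0$ is Lipschitz and $\omega w$ has zero lateral trace, then
\begin{multline*}
\sup_t\int\omega^2|w|^2+\iint\omega^2|\nabla w|^2\le C\int_{t=t_0}\omega^2|w|^2\\
+C\iint\Big[(|\nabla\omega|^2+\omega|\partial_t\omega|)|w|^2+\omega^2|F|^2+\omega^2|f||w|\Big],
\end{multline*}
where the integrals are over the domain of the equation and $C=C(\lambda,\Lambda)$. The same holds on a period cell if all functions are periodic in some space directions. If they are periodic in time, it holds over one period without the two terms at fixed times.
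\end{lemma}

\begin{proof}
Test with $\omega^2w$, and use Young's inequality together with
\[
\int\omega^2\cQ(\nabla w)\ge\frac12\int|\nabla(\omega w)|^2-2\int|\nabla\omega|^2|w|^2\ge\frac14\int\omega^2|\nabla w|^2-3\int|\nabla\omega|^2|w|^2.\qedhere
\]
\end{proof}

Let $\dd=\min(\delta,\sqrt t)$. This is comparable to the parabolic distance to $\partial_p\Omega_T$.

\begin{lemma}\label{weighted}
There is $s_0\in(0,\frac12]$, depending only on $d,N,\lambda,\Lambda$ and $\Omega_T$, such that the following hold.
\begin{itemize}
\item[(i)] Let $0\le s\le s_0$ and $u_0\in L^2(\Omega(0))$. Let $G$ be locally Lipschitz in $\{\delta>0,\ 0\le t\le T\}$, with
\[
\sup_t\int\delta^s|G|^2+\iint\delta^s(|\nabla G|^2+\delta^2|\partial_tG|^2)<\infty .
\]
Then $\cL u=0$ has a unique solution such that $\iint\delta^s(|u|^2+|\nabla u|^2)<\infty$, $u=G$ on $\partial_l\Omega_T$, and $u(t)\to u_0$ in $L^2_{loc}$ as $t\to0$. This integral is bounded in terms of $\|u_0\|_{L^2}$ and the above norms of $G$.
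\item[(ii)] Let $0<s\le s_0$. Suppose that $w=u_1-u_2$ lies in $L^2H^1_0\cap CL^2$ and that $\cL u_1-\cL u_2=\nabla\cdot F+f$ in $\Omega_T$, with $F,\delta f\in L^2$. Then
\[
\iint\dd^{s-2}|w|^2+\dd^s|\nabla w|^2\le\frac Cs\|w(0)\|_{L^2}^{2-s}\|w(0)\|_{H^{-1}}^s+C\iint\dd^s(|F|^2+\delta^2|f|^2).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $W=\delta^{s/2}(u-G)$ must solve $\partial_tW+\mathcal A(t)W=0$, where
\[
\mathcal A(t)W=-\delta^{s/2}\nabla\cdot b\big(\nabla G+\nabla(\delta^{-s/2}W),x,t\big)-\frac s2\frac{\partial_t\delta}{\delta}W+\delta^{s/2}\partial_tG .
\]
By \eqref{hardy2}, $\mathcal A(t)$ is Lipschitz from $H^1_0$ to $H^{-1}$ and $\mathcal A(\cdot)0\in L^2H^{-1}$. If $W_1-W_2=\delta^{s/2}w$, the computation in Lemma \ref{cacc} gives
\[
(\mathcal AW_1-\mathcal AW_2,W_1-W_2)\ge c\int\delta^s|\nabla w|^2-Cs\int\delta^{s-2}|w|^2 .
\]
So $\mathcal A(t)$ is strongly monotone for small $s$, and the result quoted from \cite{Lions} applies.

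(ii) Write $J=\iint\dd^{s-2}|w|^2$, $I=\iint\dd^s|\nabla w|^2$, $\mathcal R=\iint\dd^s(|F|^2+\delta^2|f|^2)$ and $I_0=\|w(0)\|_{L^2}^{2-s}\|w(0)\|^s_{H^{-1}}$. All four are finite. Apply Lemma \ref{cacc} with Lipschitz approximations of $\omega=\dd^{s/2}$. Since $|\nabla\omega|^2+\omega|\partial_t\omega|\le Cs\dd^{s-2}$, we get
\[
I\le CsJ+C\mathcal R+C(J\mathcal R)^{1/2}.
\]
It is therefore enough to prove, with $C$ independent of $s$, that
\begin{equation}\label{phardy}
J\le C(I+\mathcal R)+Cs^{-1}I_0 .
\end{equation}

Fix a large $M$ and then a small $t_*$. Where $t\ge t_*$ or $\delta\le M\sqrt t$, the weights $\dd$ and $\delta$ are comparable. The contribution of these regions to $J$ is at most $CI$, by \eqref{hardy2} and by \eqref{hardy1} along normals, respectively.

Now let $t<t_*$, $r=\sqrt t$ and $O_t=\{x:\delta(x,t)>Mr\}$. For $x\in O_t$ we have $\delta\ge r$ on $B_r(x)\times[0,t]$. Let $\varphi_r$ be a standard mollifier supported in $B_r$, and put
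\[
H(t)=\big\||\nabla w|+|F|+\delta|f|\big\|_{L^2(\{\delta(\cdot,t)\ge\sqrt t\})}.
\]
Then $\|w(t)-\varphi_r*w(t)\|_{L^2(O_t)}\le CrH(t)$. Integrating the equation for $w$ against $\varphi_r$ over $(0,t)$ gives
\[
\|\varphi_r*w(t)\|_{L^2(O_t)}\le C\min\big(\|w(0)\|_{L^2},r^{-1}\|w(0)\|_{H^{-1}}\big)+\frac Cr\int_0^tH .
\]
Square these two bounds and integrate them against $t^{s/2-1}dt$. The minimum contributes at most $Cs^{-1}I_0$. By \eqref{hardy1}, the other terms contribute at most $C\int t^{s/2}H^2\,dt\le C(I+\mathcal R)$. This proves \eqref{phardy}.
\end{proof}

From now on $s=s_0$. The solution $u^\eps$ of \eqref{main} is given by part (i) with exponent $0$ and $G=g_\eps$.

\section{The Boundary Layer Problems}\label{s3}

\subsection{Rational normal case}
Let $n$ be rational and $\Gamma_n=\Z^d\cap n^\perp$. Let $\rho(n)\ge1$ be the least $\rho$ such that $\Gamma_n$ contains $d-1$ independent vectors of length at most $\rho$. Nonzero vectors of the dual of $\Gamma_n$ have length at least $1/\rho(n)$, so the torus $n^\perp/\Gamma_n$ has Poincar\'e constant at most $\rho(n)$.

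Write $z=y\cdot n$. For a $\Gamma_n\times\Z$-periodic function $\varphi(y,\tau)$, let $\langle\varphi\rangle_y$ be its mean over this torus at fixed $(z,\tau)$, and let $\langle\varphi\rangle$ be its mean over the torus and over $\tau$. If $\varphi\ge0$ and $R\ge\rho(n)$, the integral of $\varphi$ over a tangential ball of radius $R$ is at most $CR^{d-1}\langle\varphi\rangle_y$. Fix a smooth cutoff $\zeta$ with $\zeta(0)=1$ and $\zeta=0$ on $[1,\infty)$.

\begin{lemma}\label{half}
Let $n$ be rational, $\rho=\rho(n)$ and $p\in\R^{d+1}$. Then (R) has a unique $\Gamma_n\times\Z$-periodic solution $V=V_{p,n}$ with $\int_0^\infty\langle|\nabla V|^2\rangle\,dz<\infty$. There is $\mu=\mu(p,n)\in\R^N$ with $|\mu|^2\le C\rho$ such that
\begin{align}
\int_Z^\infty\big\langle|\nabla V|^2+\rho^{-2}|V-\mu|^2\big\rangle\,dz&\le Ce^{-cZ/\rho}&&\text{for }Z\ge0,\label{decay}\\
\sup_\tau\int_0^Z\langle|V|^2\rangle_y\,dz&\le CZ^2&&\text{for }Z\ge1.\label{suptime}
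\end{align}
The constants do not depend on $p$ or $n$.
\end{lemma}

\begin{proof}
Put $\tilde g=\zeta(z)g^p$. For $R>2$ let $V_R$ be the periodic solution in $\{0<z<R\}$ that equals $\tilde g$ on both faces. Lemma \ref{cacc} with $\omega=1$ and \eqref{hardy1} give $\int_0^R\langle|\nabla V_R|^2\rangle\le C$.

Let $\omega_R(z)=\min\big(1,2\log_+(R/z)/\log R\big)$, so that $|\omega_R'|\le2/(z\log R)$. For $R'>R$, Lemma \ref{cacc} and \eqref{hardy1} give
\[
\int_0^{\sqrt R}\langle|\nabla(V_R-V_{R'})|^2\rangle\le C(\log R)^{-2}.
\]
Hence $V_R$ converges locally in energy to a solution $V$. The same argument proves uniqueness.

Let $E(Z)=\int_Z^\infty\langle|\nabla V|^2\rangle$, so that $E(0)\le C$. Since $\rho\ge1$, \eqref{poinc} gives a constant $c_Z$ with
\[
\int_Z^{Z+\rho}\langle|V-c_Z|^2\rangle\le C\rho^2\big(E(Z)-E(Z+\rho)\big).
\]
Apply Lemma \ref{cacc} to the solutions $V$ and $c_Z$, with the weight $\omega_R\min(1,(z-Z)_+/\rho)$, and let $R\to\infty$. The terms containing $\omega_R'$ tend to zero by \eqref{hardy1}. We obtain $E(Z+\rho)\le C(E(Z)-E(Z+\rho))$, and hence $E(Z)\le Ce^{-cZ/\rho}$.

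Using \eqref{poinc} on intervals of length $2\rho$ gives $|c_Z-c_{Z+\rho}|^2\le C\rho E(Z)$. So $c_{j\rho}$ converges exponentially to a vector $\mu$, and \eqref{decay} follows.

By \eqref{hardy1}, $\int_0^Z\langle|V-\tilde g|^2\rangle\le CZ^2$. With $Z=\rho$ this gives $|c_0|^2\le C\rho$, and then $|\mu|^2\le C\rho$. It also gives \eqref{suptime}, by Lemma \ref{cacc} applied to $V$ and $\tilde g$ with a cutoff that equals one on $\{z\le Z,\ 0\le\tau\le1\}$ and vanishes for $z\ge2Z$ and for $\tau\le-1$.
\end{proof}

\subsection{General normal case}
For $\nu\in S^{d-1}$ and $\xi\in\Z^d\setminus\{0\}$, let $L_\xi>0$ be the root of
\begin{equation}\label{root}
L_\xi^2|\xi|+K^{-1}L_\xi|\xi\wedge\nu|=\eps .
\end{equation}
Define $L_\eps(\nu)=\max_\xi L_\xi$. The maximum is attained because $L_\xi^2\le\eps/|\xi|$. Fix $\theta=2^{-10}$.

\begin{lemma}\label{scale}
Write $L=L_\eps(\nu)$.
\begin{itemize}
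\item[(i)] We have $K\eps/2\le L\le\sqrt\eps$ and $|L_\eps(\nu)-L_\eps(\nu')|\le|\nu-\nu'|/K$. If $\theta\le\vartheta\le1$, then $\vartheta L\le L_{\vartheta\eps}(\nu)\le2\sqrt\vartheta L$.
\item[(ii)] We have $L^4\le K^2\eps^{3-2\sigma}\cD_\sigma(\nu)^{-2}$. If (N) holds, then for every $\sigma>0$
\begin{equation}\label{L4}
\int_{\partial_l\Omega_T}L_\eps(\nu)^4\le C_\sigma\eps^{3-\sigma}.
\end{equation}
\item[(iii)] For each $x\in\R^d$ there is $m\in\Z^d$ with $|x-\eps m|\le CL/K$ and $|(x-\eps m)\cdot\nu|\le CL^2$.
\item[(iv)] There is a rational $n$ with $|n-\nu|\le KL$ and $\rho(n)\le C_0L/(K\eps)$, where $C_0=C_0(d)$.
\end{itemize}
\end{lemma}

We call any $n$ as in (iv) an \emph{$\eps$-approximant} of $\nu$.

\begin{proof}
(i) The upper bound is clear. For the lower bound take $|\xi|=1$ and use $L_\xi\le\sqrt\eps\le1/K$. The positive root of $X^2+\beta X=\eps/|\xi|$ is a $\frac12$-Lipschitz function of $\beta\ge0$, which gives the Lipschitz bound. For the last claim, substitute $\vartheta L_\xi$ and $2\sqrt\vartheta L_\xi$ in the equation \eqref{root} for $\vartheta\eps$, and use $K_\eps\le K_{\vartheta\eps}\le2K_\eps$.

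(ii) A maximizing $\xi$ satisfies $|\xi\wedge\nu|\le K\eps/L$ and $|\xi|\le\eps/L^2\le1/\eps$. Hence $\cD_\sigma(\nu)\le K\eps^{3/2-\sigma}L^{-2}$, which is the first claim. Combining it with $L^4\le\eps^2$ gives $L^4\le K^2\eps^{3-3\sigma}\cD_\sigma(\nu)^{-2+2\sigma}$, and \eqref{L4} follows.

(iii) Let $\mathsf T$ be the linear map that multiplies $\nu^\perp$ by $K/L$ and $\nu$ by $L^{-2}$. The lattice $\Gamma=\eps\mathsf T\Z^d$ has dual $\eps^{-1}\mathsf T^{-1}\Z^d$. For $\xi\ne0$ we have $L\ge L_\xi$ and $L^2\le L/K$, so
\[
\eps\le L^2|\xi\cdot\nu|+2K^{-1}L|\xi\wedge\nu|\le3|\mathsf T^{-1}\xi|.
\]
By the transference theorem, every point is within $3C_d$ of $\Gamma$. Apply this to the point $\mathsf Tx$.

(iv) Take an orthonormal basis $e_1,\dots,e_{d-1}$ of $\nu^\perp$ and points $\gamma_i\in\Gamma$ within $3C_d$ of $Me_i$. For $M=M(d)$ large, the $\gamma_i$ span the graph over $\nu^\perp$ of a linear function of slope at most one. The integer vectors $\eps^{-1}\mathsf T^{-1}\gamma_i$ then have length at most $C_0L/(K\eps)$, and they span a graph of slope at most $KL$. Let $n$ be its unit normal with $n\cdot\nu>0$.
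\end{proof}

\section{Homogenization near the Lateral Boundary}\label{s4}

Fix a constant $A\ge2$. In this section the constants, and the required smallness of $\eps$, may depend on $A$. Let $p=(x_p,t_p)\in\overline{\partial_l\Omega_T}$, and write
\[
L=L_\eps(\nu(p)),\qquad\cE=L^{d+5}\eps^{-3},\qquad S=S_{KL}(p)\cap\{\delta>0\}.
\]
The set $S$ may extend outside the time interval $[0,T]$.

\begin{definition}\label{model}
A \emph{model at $p$} is a triple $(q,n,m)$, with $q\in\R^{d+1}$, $n$ rational and $m\in\Z^d$, such that
\[
|q-p|_*\le AL,\qquad|n-\nu(p)|\le AKL,\qquad\rho(n)\le\frac{AL}{K\eps},\qquad|(x_p-\eps m)\cdot n|\le AKL^2 .
\]
\end{definition}

\begin{remark}\label{rem}
Let $p'\in\overline{\partial_l\Omega_T}$ satisfy $|p'-p|_*\le CL$. Then $|\nu(p')-\nu(p)|\le CL$ and $|(x_{p'}-x_p)\cdot\nu(p)|\le CL^2$. By Lemma \ref{scale}(i), $L_\eps(\nu(p'))$ is comparable to $L$. We note two consequences.

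(a) Every model at $p'$ is a model at $p$ with a larger constant $A$.

(b) Let $n$ be an $\eps'$-approximant of $\nu(p')$, where $\theta\le\eps'/\eps\le\theta^{-1}$. For $A$ large, the pair $(p',n)$ satisfies the first three conditions of Definition \ref{model}. The vector $m$ from Lemma \ref{scale}(iii), applied to $x_p$, gives $|(x_p-\eps m)\cdot n|\le C(1+A)L^2$. So $(p',n,m)$ is a model at $p$.
\end{remark}

Given a model, put $\beta=\delta-(x-\eps m)\cdot n$ and $\Phi=x-\eps m+\beta n$. Then $\Phi\cdot n=\delta$, so $\Phi$ maps the boundary into the hyperplane $n^\perp$. Define
\begin{equation}\label{defv}
v=V_{q,n}\Big(\frac\Phi\eps,\frac t{\eps^2}\Big)+\zeta\Big(\frac\delta\eps\Big)e,\qquad e=g_\eps-g^q\Big(\frac\Phi\eps,\frac t{\eps^2}\Big).
\end{equation}
This formula does not involve $p$, and $v=g_\eps$ on the lateral boundary.

\begin{lemma}\label{resid}
In $S$ we have $\cL_\eps v=\nabla\cdot F+f$, and with $\mu=\mu(q,n)$,
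\begin{align}
\int_S|F|^2+\delta^2|f|^2&\lesssim\cE,\label{r1}\\
\int_{S\cap\{\delta>L/A\}}|\nabla v|^2+L^{-2}|v-\mu|^2&\lesssim\cE,\label{r2}\\
\int_S|\nabla v|^2+\sup_t\int_{\{x:(x,t)\in S\}}|v|^2\,dx&\lesssim L^{d+1}/\eps .\label{r3}
\end{align}
\end{lemma}

\begin{proof}
Let $h=L^2/\eps$, and note that $h\ge L\ge\eps$. In $S_{KL}(p)$,
\[
|\beta|\lesssim L^2=\eps h,\qquad|\nabla\beta|\le CKL,\qquad|\nabla^2\beta|+|\partial_t\beta|\le C .
\]
So $\Phi(\cdot,t)$ is a diffeomorphism, and $B=(\nabla\Phi)^{-1}$ satisfies $|B-I|\lesssim L$ and $|\nabla B|\le C$. Also $\Phi/\eps-x/\eps=\beta n/\eps-m$. By (A2), the function $\tilde e=\zeta(\delta/\eps)e$ is bounded, $|\nabla\tilde e|\le C/\eps$, and
\[
|\nabla\tilde e|+\eps|\partial_t\tilde e|\lesssim\frac h\eps\one_{\{\delta<\eps\}}.
\]

Put $\Xi=\eps^{-1}(\nabla V_{q,n})(\Phi/\eps,t/\eps^2)$. In the variables $(y,\tau)=(\Phi/\eps,t/\eps^2)$, the set $S$ lies over a tangential ball of radius $KL/\eps\ge\rho(n)$ and a time interval of length $2(KL/\eps)^2$. Lemma \ref{half} therefore gives $\int_S|\Xi|^2\lesssim L^{d+1}/\eps$, and it gives \eqref{r3}.

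Where $\delta>L/A$, we have $\tilde e=0$ and $z=\delta/\eps\ge K\rho(n)/A^2$. By \eqref{decay}, the left side of \eqref{r2} is $\lesssim e^{-cK}L^{d+1}/\eps\le C\cE$.

Let $\Theta=a_\infty(\Xi,\Phi/\eps,t/\eps^2)$. Using (R), the homogeneity of $a_\infty$ and the chain rule, we find
\[
\partial_tv=\nabla\cdot(\Theta B^T)+f,\qquad|f|\le C|\Xi|+|\partial_t\tilde e| .
\]
Set $F=\Theta B^T-a(\nabla v,x/\eps,t/\eps^2)$. Since $\nabla v=\Xi\nabla\Phi+\nabla\tilde e$ and $\delta\le2KL$ in $S$, conditions (A1)--(A3) give
\[
|F|+\delta|f|\lesssim h|\Xi|+1+\frac h\eps\one_{\{\delta<\eps\}}.
\]
The integral of the square over $S$ is $\lesssim h^2L^{d+1}/\eps+L^{d+2}\le2\cE$.
\end{proof}

The next lemma takes the place of the comparison principle. Two models agree on the boundary and are each nearly constant away from it. We show that they are then close to each other.

\begin{lemma}\label{compare}
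Let $v_1,v_2$ be the functions \eqref{defv} for two models at $p$, and let $\mu_1,\mu_2$ be their boundary layer limits. Then
\[
\int_{S_{AL}(p)\cap\{\delta>0\}}|\nabla(v_1-v_2)|^2+\delta^{-2}|v_1-v_2|^2\lesssim\cE,\qquad|\mu_1-\mu_2|^2\lesssim\frac{L^5}{\eps^3}.
\]
\end{lemma}

\begin{proof}
Let $w=v_1-v_2$, which vanishes on the lateral boundary. Let $H=2AL$ and $M=e^{1/\kappa}$, where $\kappa\in(0,1)$ will be a small constant. Define
\begin{gather*}
\omega_0=\exp\Big(-\frac{\kappa\,(H^2+|x-x_p|^2+|t-t_p|)^{1/2}}{M^2H}\Big),\qquad\alpha=\exp\Big(-\frac{\kappa KL}{3M^2H}\Big),\\
\omega=(\omega_0-\alpha)_+\big(1-\kappa\log_+(\delta/H)\big)_+ .
\end{gather*}
Then $\omega$ vanishes outside $S_{KL/2}(p)\cap\{\delta<MH\}$, and
\[
|\nabla\omega|^2+\omega|\partial_t\omega|\le C\kappa\,\omega_0^2\,\delta^{-2}.
\]
Let $\mathcal N$ be the union of those normal segments $\{0<\delta<MH\}$, at fixed times, that meet $S_{KL/2}(p)$. For small $\eps$ we have $\mathcal N\subset S$. Along each segment $\omega_0$ varies by a bounded factor, so \eqref{hardy1} gives
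\begin{equation}\label{lochardy}
\int_{\mathcal N}\omega_0^2\,\delta^{-2}|w|^2\le CI,\qquad I:=\int_{\mathcal N}\omega_0^2|\nabla w|^2 .
\end{equation}
The constants in the last two displays do not depend on $\kappa$.

Let $\mathcal R\lesssim\cE$ be the sum of the left sides of \eqref{r1} for the two models. Lemma \ref{cacc} and \eqref{lochardy} give
\[
\int\omega^2|\nabla w|^2\le C\kappa I+C\mathcal R+C(I\mathcal R)^{1/2}.
\]
On the other hand, $\omega_0\le\omega+\alpha$ where $\delta\le H$. Hence
\[
I\le2\int\omega^2|\nabla w|^2+2\alpha^2\int_S|\nabla w|^2+\int_{S\cap\{\delta>H\}}|\nabla w|^2 .
\]
Fix $\kappa$ so small that the term $C\kappa I$ can be absorbed. Then $\alpha=e^{-cK}$, and the last two terms are $\lesssim\cE$ by \eqref{r3} and \eqref{r2}. Therefore $I\lesssim\cE$.

The set $S_{AL}(p)\cap\{\delta>0\}$ lies in $\mathcal N$, and $\omega_0\ge c$ on it. Together with \eqref{lochardy}, this proves the first estimate. The part of this set where $\delta>L/A$ has volume at least $cL^{d+2}$. So the first estimate and \eqref{r2} give $L^d|\mu_1-\mu_2|^2\lesssim\cE$.
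\end{proof}

\section{Regularity of the Homogenized Boundary Data}\label{s5}

From now on we assume (N). We first construct partitions of unity near the boundary. Let $\eps_k=\theta^k$ for $k\ge k_0$, with $k_0$ large, and let $L_k(x,t)=L_{\eps_k}(\nu(x,t))$ near the lateral boundary. By Lemma \ref{scale}(i),
\[
\theta L_k\le L_{k+1}\le L_k/16,\qquad|L_k(p)-L_k(q)|\le C|p-q|_*/K_{\eps_k}.
\]
Choose a maximal family of points $p_{k,j}\in\overline{\partial_l\Omega_T}$, $j\ge1$, such that the sets $S_{L_{k,j}/10}(p_{k,j})$ are disjoint, where $L_{k,j}=L_k(p_{k,j})$. Since $L_k$ is nearly constant at scale $L_k$, the sets $S_{L_{k,j}/2}(p_{k,j})$ cover $\Omega_T\cap\{\delta\le L_k/5\}$, and the sets $S_{3L_{k,j}}(p_{k,j})$ have bounded overlap.

Take bump functions $0\le\tilde\phi_j\le1$ that equal one on $S_{L_{k,j}/2}(p_{k,j})$ and are supported in $S_{L_{k,j}}(p_{k,j})$. Put
\[
\phi_{k,j}=\tilde\phi_j\prod_{i<j}(1-\tilde\phi_i),\qquad\eta_k=\sum_j\phi_{k,j}.
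\]
Then in $\Omega_T$
\begin{equation}\label{pou}
\begin{gathered}
L_{k,j}|\nabla\phi_{k,j}|+L_{k,j}^2|\partial_t\phi_{k,j}|\le C,\\
\eta_k=1\ \text{ where }\delta\le L_k/5,\qquad\eta_k=0\ \text{ where }\delta\ge2L_k .
\end{gathered}
\end{equation}
In particular $\eta_k\eta_{k+1}=\eta_{k+1}$. Each of the disjoint sets above contains a piece of $\partial_l\Omega_T$ of measure at least $cL_{k,j}^{d+1}$. Writing $\cE_{k,j}=L_{k,j}^{d+5}\eps_k^{-3}$, we deduce from \eqref{L4} that
\begin{equation}\label{sumE}
\sum_j\cE_{k,j}\le C_\sigma\eps_k^{-\sigma}\qquad\text{for every }\sigma>0 .
\end{equation}

Choose an $\eps_k$-approximant $n_{k,j}$ of $\nu(p_{k,j})$, and let $\mu_{k,j}=\mu(p_{k,j},n_{k,j})$. Define in $\Omega_T$ the locally finite sum
\[
G=\sum_{k\ge k_0}(1-\eta_{k+1})\sum_j\phi_{k,j}\,\mu_{k,j}.
\]
Let $Z_{k,j}=\Omega_T\cap\supp\phi_{k,j}\cap\{\delta\ge L_{k+1}/5\}$. On this set $\delta$ is comparable to $L_{k,j}$. In estimates at level $k$, the symbol $\lesssim$ refers to $K_{\eps_k}$.

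\begin{theorem}\label{gbar}
For almost every $p\in\partial_l\Omega_T$ the limit
\[
\bar g(p):=\lim_{\eps\to0}\mu(p,n_\eps)
\]
exists and does not depend on the choice of the $\eps$-approximants $n_\eps$ of $\nu(p)$. The lateral trace of $G$ is $\bar g$. For every $s'>0$,
\begin{equation}\label{Gen}
\sup_t\int\delta^{s'}|G|^2+\iint\delta^{s'}(|\nabla G|^2+\delta^2|\partial_tG|^2)<\infty .
\end{equation}
Moreover, for $k>k_0$,
\begin{equation}\label{Gloc}
|G-\mu_{k,j}|^2+\delta^2|\nabla G|^2+\delta^4|\partial_tG|^2\lesssim L_{k,j}^5\eps_k^{-3}\qquad\text{on }Z_{k,j}.
\end{equation}
\end{theorem}

\begin{proof}
The coefficients in the definition of $G$ add up to $\sum_k(\eta_k-\eta_{k+1})=\eta_{k_0}$. This equals one near $Z_{k,j}$ when $k>k_0$. By \eqref{pou}, only boundedly many terms $(k',j')$ contribute at a point of $Z_{k,j}$. They have $|k'-k|\le1$ and $|p_{k',j'}-p_{k,j}|_*\le CL_{k,j}$. By Remark \ref{rem}(b) and Lemma \ref{compare}, they satisfy
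\[
|\mu_{k',j'}-\mu_{k,j}|^2\lesssim L_{k,j}^5\eps_k^{-3}.
\]
Subtracting $\mu_{k,j}$ from each term and using \eqref{pou} gives \eqref{Gloc}.

The sets $Z_{k,j}$ with $k>k_0$ cover $\Omega_T\cap\{\delta\le L_{k_0+1}/5\}$, and on the rest of $\Omega_T$ the function $G$ is Lipschitz. By \eqref{Gloc} and $L_{k,j}^2\le\eps_k$,
\[
\int_{Z_{k,j}}\delta^{s'}(|\nabla G|^2+\delta^2|\partial_tG|^2)\lesssim\eps_k^{s'/2}\cE_{k,j}.
\]
By \eqref{sumE} with $\sigma=s'/4$, this is summable over $j$ and $k$. Lemma \ref{half} gives $|\mu_{k,j}|^2\le CL_{k,j}/\eps_k\le C/L_{k,j}$, so $|G|^2\le C/\delta$. This proves \eqref{Gen}.

By (N), $\cD:=\cD_{1/8}(\nu(p))>0$ for almost every $p$. Fix such a point $p=(x,t)$. Lemma \ref{scale}(i),(ii) gives $L_\eps(\nu(p))^5\eps^{-3}\lesssim\eps^{1/4}\cD^{-2}$. So if $\theta\eps\le\eps'\le\eps$, then by Remark \ref{rem}(b) and Lemma \ref{compare}
\[
|\mu(p,n_\eps)-\mu(p,n_{\eps'})|\lesssim\eps^{1/8}/\cD
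\]
for any choice of the two approximants. Summing a geometric series shows that the limit exists and is independent of these choices.

Finally, suppose that $(x+z\nu(p),t)\in Z_{k,j}$. Then \eqref{Gloc} and Lemma \ref{compare} give
\[
|G(x+z\nu(p),t)-\mu(p,n_{\eps_k})|\lesssim\eps_k^{1/8}/\cD .
\]
As $z\to0$ we have $k\to\infty$. Hence the trace of $G$ at $p$ is $\bar g(p)$.
\end{proof}

\begin{corollary}\label{wp}
For every $u_0\in L^2(\Omega(0))$ there is a unique $\bar u$ with $\iint\delta^s(|\bar u|^2+|\nabla\bar u|^2)<\infty$ such that
\begin{equation}\label{hom2}
\partial_t\bar u=\nabla\cdot\bar a(\nabla\bar u)\ \text{ in }\Omega_T,\qquad\bar u=\bar g\ \text{ on }\partial_l\Omega_T,\qquad\bar u(0)=u_0 .
\end{equation}
It satisfies
\begin{equation}\label{half-s}
\iint\delta^{s/2}\big(|\bar u|^2+|\nabla\bar u|^2+\delta^{-2}|\bar u-G|^2\big)\le C .
\end{equation}
\end{corollary}

\begin{proof}
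By \eqref{Gen}, we can apply Lemma \ref{weighted}(i) with exponent $s/2$ for existence and with exponent $s$ for uniqueness. The last term in \eqref{half-s} is controlled by \eqref{hardy2}.
\end{proof}

\section{Homogenization in the Interior}\label{s6}

We use the standard two-scale expansion with flux correctors; see \cite{GS} for linear parabolic systems. The point to note is that \eqref{half-s} makes the error small near $\partial_p\Omega_T$, although $\bar g$ and $u_0$ are rough.

\begin{proposition}\label{interior}
Let $\bar u$ solve \eqref{hom2}, and let $R=\eps^{1/8}$. There is a function $v_0$, equal to $\bar u$ where $\dd\le R/2$, such that $\|v_0-\bar u\|_{L^2(\Omega_T)}\le C\sqrt\eps$ and
\[
\cL_\eps v_0=\nabla\cdot F_0+f_0,\qquad\iint\dd^s(|F_0|^2+\delta^2|f_0|^2)\le C\eps^{s/16}.
\]
\end{proposition}

\begin{proof}
Let $r=R^2=\eps^{1/4}$. By \eqref{half-s}, $\iint_{\{\dd>R/8\}}|\nabla\bar u|^2\le C/R$. Let $p'$ be a space-time vector with $|p'|_*\le Cr$ and nonpositive time component. The translate $\bar u(\cdot+p')$ solves the same system as $\bar u$. Lemma \ref{cacc} with a cutoff at scale $R$, followed by \eqref{poinc} at scale $r$, gives
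\begin{equation}\label{transl}
\iint_{\{\dd>R/2\}}|\nabla\bar u(\cdot+p')-\nabla\bar u|^2\le\frac C{R^2}\iint_{\{\dd>R/4\}}|\bar u(\cdot+p')-\bar u|^2\le\frac{Cr^2}{R^3}=CR .
\end{equation}

Take a smooth partition of unity $\{\psi_i\}$ subordinate to a grid of overlapping boxes $\mathcal C_i$, of size $r$ in space and $r^2$ in time. Keep only the boxes that meet $\Omega_T\cap\{\dd\ge R\}$. Let $P_i$ be the mean of $\nabla\bar u$ over the box obtained by moving $\mathcal C_i$ backward in time by its own length. This box lies in $\Omega_T\cap\{\dd>R/2\}$. Averaging \eqref{transl} over $p'$ gives
\begin{equation}\label{Pi}
\sum_i\int_{\mathcal C_i\cap\Omega_T}|\nabla\bar u-P_i|^2+\sum_{\mathcal C_i\cap\mathcal C_{i'}\ne\emptyset}r^{d+2}|P_i-P_{i'}|^2\le CR .
\end{equation}
We also have $\sum_ir^{d+2}|P_i|^2\le C/R$.

Let $\chi_i=\chi_{P_i}$ and $\Theta_i=a(P_i+\nabla\chi_i,\cdot)-\bar a(P_i)$. This flux is periodic with mean zero. Separating its spatial mean, we can write
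\[
\Theta_i=\nabla_y\cdot\Sigma_i+B_i'(\tau)
\]
with periodic $\Sigma_i(y,\tau)$ and $B_i(\tau)$. The $L^2$ norms of $\chi_i$, $\nabla\chi_i$, $\Sigma_i$ and $B_i$ on the period cell are at most $C|P_i|$. Evaluating all periodic functions at $(x/\eps,t/\eps^2)$, we define
\[
v_0=\bar u+\sum_i\big(\eps\psi_i\chi_i+\eps^2B_i\nabla\psi_i\big).
\]
Then $\|v_0-\bar u\|_{L^2}\le C\eps R^{-1/2}\le C\sqrt\eps$. Since $\partial_\tau\chi_i=\nabla_y\cdot\Theta_i$, a direct computation gives $\cL_\eps v_0=\nabla\cdot F_0+f_0$ with
\begin{align*}
F_0&=\bar a(\nabla\bar u)+\sum_i\psi_i\Theta_i-a\big(\nabla v_0,\tfrac x\eps,\tfrac t{\eps^2}\big)-\eps\sum_i\Sigma_i\nabla\psi_i,\\
f_0&=\sum_i\big(\eps\Sigma_i:\nabla^2\psi_i+\eps\chi_i\partial_t\psi_i+\eps^2B_i\nabla\partial_t\psi_i\big).
\end{align*}
The function $f_0$, the last term of $F_0$, and $\nabla v_0-\nabla\bar u-\sum_i\psi_i\nabla_y\chi_i$ all have $L^2$ norm at most $C\eps r^{-2}R^{-1/2}\le CR^{1/2}$. We ignore these terms from here on.

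Where $\dd\ge R$ we have $\sum_i\psi_i=1$. There $F_0$ reduces to
\[
\sum_i\psi_i\Big[\bar a(\nabla\bar u)-\bar a(P_i)+a(P_i+\nabla_y\chi_i,\cdot)-a\Big(\nabla\bar u+\sum_{i'}\psi_{i'}\nabla_y\chi_{i'},\cdot\Big)\Big].
\]
By (A1), \eqref{chi} and \eqref{Pi}, its squared $L^2$ norm is at most $CR$. Where $\dd<R$, it is bounded by $C|\nabla\bar u|+C\sum_i\psi_i(|P_i|+|\nabla_y\chi_i|)$. The weighted integral of its square over this region is therefore at most
\[
C\iint_{\{\dd<2R\}}\dd^s|\nabla\bar u|^2\le CR^{s/2}\iint\delta^{s/2}|\nabla\bar u|^2\le CR^{s/2}.\qedhere
\]
\end{proof}

\section{Convergence and Conclusions}\label{s7}

We prove the convergence theorem for general initial data, because the elliptic case will need it.

\begin{theorem}\label{final}
Assume (A1)--(A3), (O) and (N). Let $u_0^\eps,u_0\in L^2(\Omega(0))$ satisfy $\|u_0^\eps\|_{L^2}\le C$ and $\|u_0^\eps-u_0\|_{H^{-1}}\le C\eps$. Let $u^\eps$ solve $\cL_\eps u^\eps=0$ in $\Omega_T$, with lateral data $g_\eps$ and initial data $u_0^\eps$. Let $\bar u$ solve \eqref{hom2}. Then
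\[
\|u^\eps-\bar u\|_{L^2(\Omega_T)}\le C\eps^{s/32}.
\]
\end{theorem}

\begin{proof}
Choose $k$ with $\eps_{k+1}<\eps\le\eps_k$, and drop the index $k$ from $p_{k,j}$, $n_{k,j}$, $L_{k,j}$, $\cE_{k,j}$, $\mu_{k,j}$ and $\phi_{k,j}$. By Remark \ref{rem}(b), for each $j\ge1$ there is a model $(p_j,n_j,m_j)$ at $p_j$ for the parameter $\eps$. Let $v_j$ be the corresponding function \eqref{defv}, and let $F_j,f_j$ be given by Lemma \ref{resid}. Since $L_\eps(\nu)$ is comparable to $L_k$, we can fix $A$ so large that the estimates of Section \ref{s4} apply on the sets used below.

Let $v_0$ be given by Proposition \ref{interior}. Put $\phi_0=1-\eta_k$ and
\[
U=\sum_{j\ge0}\phi_jv_j .
\]
Then $U=g_\eps$ on $\partial_l\Omega_T$. Also $U\in L^2H^1$, because $\phi_0$ vanishes near the lateral boundary. We estimate the residual of $U$ and its initial error, and then apply Lemma \ref{weighted}(ii).

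\smallskip

Let $\Theta_j=a(\nabla v_j,x/\eps,t/\eps^2)$. Then $\cL_\eps U=\nabla\cdot F+f$ with
\begin{align*}
F&=\sum_j\phi_j(\Theta_j+F_j)-a\big(\nabla U,\tfrac x\eps,\tfrac t{\eps^2}\big),\\
f&=\sum_j\big(v_j\partial_t\phi_j-(\Theta_j+F_j)\nabla\phi_j+\phi_jf_j\big).
\end{align*}
Let $Y_j=\Omega_T\cap\supp\phi_j$. Since $\sum_j\phi_j=1$, at a point of $Y_i$ we may subtract $v_i$ from each $v_j$ and $\Theta_i$ from each $\Theta_j$ in the formula for $f$. At such a point we also have
\[
\nabla U-\nabla v_i=\sum_j\big(\phi_j\nabla(v_j-v_i)+(v_j-v_i)\otimes\nabla\phi_j\big).
\]
By \eqref{pou}, $\delta|\nabla\phi_j|+\delta^2|\partial_t\phi_j|\le C$. It follows that
\begin{equation}\label{glue}
|F|+\delta|f|\le C\sum_j\one_{Y_j}(|F_j|+\delta|f_j|)+C\sum_{i,j}\one_{Y_i\cap Y_j}\Big(|\nabla(v_i-v_j)|+\frac{|v_i-v_j|}\delta\Big).
\end{equation}
Only boundedly many terms are nonzero at each point. We square each term and integrate it against $\dd^s$.

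The term containing $F_0$ and $f_0$ contributes at most $C\eps^{s/16}$. For $j\ge1$ we have $\dd^s\le\delta^s\le C\eps^{s/2}$ on $Y_j$. By \eqref{r1}, Remark \ref{rem}(a) and Lemma \ref{compare}, the terms whose indices are all at least $1$ contribute $\lesssim\eps^{s/2}\sum_j\cE_j$. By \eqref{sumE} this is at most $C\eps^{s/4}$.

It remains to consider $Y_0\cap Y_j$ with $j\ge1$. There $v_0=\bar u$ and $\delta\ge L_k/5$, so this set lies in $Z_{k,j}$. We bound
\begin{multline*}
|\nabla(\bar u-v_j)|+\frac{|\bar u-v_j|}\delta\\
\le\Big(|\nabla\bar u|+\frac{|\bar u-G|}\delta\Big)+\Big(\frac{|G-\mu_j|}\delta+|\nabla v_j|+\frac{|v_j-\mu_j|}\delta\Big).
\end{multline*}
Since $\delta^s\le C\eps^{s/4}\delta^{s/2}$ on these sets, the first bracket contributes at most $C\eps^{s/4}$ in total, by \eqref{half-s}. The second contributes $\lesssim\eps^{s/2}\sum_j\cE_j$, by \eqref{Gloc} and \eqref{r2}. We conclude that
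\begin{equation}\label{total}
\iint\dd^s(|F|^2+\delta^2|f|^2)\le C\eps^{s/16}.
\end{equation}

\smallskip

Next let $w=u^\eps-U$. Since $v_0(0)=u_0$,
\[
w(0)=u_0^\eps-u_0+w',\qquad w'=\sum_{j\ge1}\phi_j(0)\big(u_0-v_j(0)\big).
\]
If $\phi_j(0)\not\equiv0$, then $S_{3L_j}(p_j)$ contains a piece of $\partial\Omega(0)\times\{0\}$ of area at least $cL_j^{d-1}$. By bounded overlap, the sum of $L_j^{d-1}$ over these $j$ is bounded. Since $L_j^2\le C\eps$, \eqref{r3} gives $\|w'\|_{L^2}\lesssim1$. The function $w'$ is supported where $\delta\le C\sqrt\eps$, so \eqref{hardy2} gives $\|w'\|_{H^{-1}}\lesssim\sqrt\eps$.

Lemma \ref{weighted}(ii) and \eqref{total} now yield
\begin{equation}\label{energyrate}
\iint\dd^{s-2}|u^\eps-U|^2+\dd^s|\nabla(u^\eps-U)|^2\le C\eps^{s/16}.
\end{equation}
In particular $\|u^\eps-U\|_{L^2}^2\le C\eps^{s/16}$.

\smallskip

Finally, $U-\bar u=\phi_0(v_0-\bar u)+\sum_{j\ge1}\phi_j(v_j-\bar u)$. We have $\|v_0-\bar u\|_{L^2}^2\le C\eps$. By \eqref{collar} and \eqref{half-s}, the integral of $|\bar u|^2$ over $\{\delta\le C\sqrt\eps\}$ is at most $C\sqrt\eps$. By \eqref{r3}, the Cauchy--Schwarz inequality and \eqref{L4},
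\[
\sum_{j\ge1}\int_{Y_j}|v_j|^2\lesssim\sum_{j\ge1}\frac{L_j^{d+3}}\eps\le\frac C\eps\int_{\partial_l\Omega_T}L_k^2\le C\eps^{1/3}.
\]
Hence $\|U-\bar u\|_{L^2}^2\le C\eps^{1/4}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $u_0^\eps=g(x,x/\eps,0,0)$ and $u_0=\int_{[0,1)^d}g(x,y,0,0)\,dy$. We can write $g(x,y,0,0)-u_0(x)=\nabla_y\cdot\Psi(x,y)$ with $\Psi$ periodic in $y$ and of class $C^1$. Then
\[
u_0^\eps-u_0=\eps\nabla\cdot\big(\Psi(x,x/\eps)\big)-\eps(\nabla_x\cdot\Psi)(x,x/\eps),
\]
so $\|u_0^\eps-u_0\|_{H^{-1}}\le C\eps$. The claims follow from Lemma \ref{lemN}, Theorem \ref{gbar}, Corollary \ref{wp} and Theorem \ref{final}, with $\gamma=s/32$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $T=1$. By uniqueness, $\chi_P$ and $V_{p,n}$ do not depend on $\tau$. So $\bar a$ is the elliptic homogenized flux, and $\bar g$ does not depend on $t$. The function $\bar G=\int_0^1G\,dt$ has trace $\bar g$ and satisfies $\int_\Omega\delta^s(|\bar G|^2+|\nabla\bar G|^2)<\infty$.

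With $G=\bar G$ and $b=\bar a$, the operator $\mathcal A$ in the proof of Lemma \ref{weighted}(i) is independent of time, Lipschitz and strongly monotone. It is therefore invertible. Hence the homogenized elliptic problem has a unique solution $\bar u$ with $\int_\Omega\delta^s(|\bar u|^2+|\nabla\bar u|^2)<\infty$, and $\bar u\in L^2(\Omega)$ by \eqref{collar}. This function is also the solution of \eqref{hom2} with $u_0=\bar u$.

Let $\tilde u^\eps$ solve $\cL_\eps\tilde u^\eps=0$ with lateral data $g(x,x/\eps)$ and initial data $\bar u$. Theorem \ref{final} gives $\|\tilde u^\eps-\bar u\|_{L^2(\Omega\times(0,1))}\le C\eps^\gamma$. The elliptic solution $u^\eps$ solves the same parabolic system with the same lateral data. Put $D=\|u^\eps-\bar u\|_{L^2(\Omega)}<\infty$. The energy and Poincar\'e inequalities give $\|\tilde u^\eps(t)-u^\eps\|_{L^2(\Omega)}\le e^{-ct}D$. Therefore
\[
D\le C\eps^\gamma+\Big(\int_0^1e^{-2ct}\,dt\Big)^{1/2}D .
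\]
The coefficient of $D$ on the right is less than one and independent of $\eps$, so $D\le C\eps^\gamma$.
\end{proof}

\end{document}
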